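\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cG{{\mathcal G}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cW{{\mathcal W}}
\newcommand\De{\Delta}
\newcommand\Ga{\Gamma}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\la{\lambda}
\newcommand\eps{\epsilon}
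\newcommand\ol{\overline}
\newcommand\Aut{\mathrm{Aut}}

\begin{document}
\title[Uniform strict inequalities for connective constants]
{Uniform strict inequalities\\ for connective constants\\ of quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grimmett and Li showed, under algebraic hypotheses, that the connective
constant $\mu$ of a transitive graph rises when edges are added and falls
on passing to a quotient. We answer their two questions on the removal of
these hypotheses, and we show that the change in $\mu$ is bounded below in
terms of local parameters only. For quotients by normal subgroups, we
determine all cases of equality. The uniformity rests on a
Hammersley--Welsh bound $\si_n\le\mu^ne^{C\sqrt n}$ for the number of
$n$-step self-avoiding walks on an arbitrary infinite quasi-transitive graph,
with $C$ depending only on the degree and the number of orbits. This bound
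also proves Benjamini's locality conjecture for connective constants.
\end{abstract}

\keywords{Self-avoiding walk, connective constant, quasi-transitive graph,
Cayley graph, covering map, locality}
\subjclass[2020]{05C30, 82B20, 60K35}
\maketitle

\section{Introduction}\label{sec:intro}

A self-avoiding walk (SAW) on a graph is a walk whose vertices are distinct.
On an infinite graph $G$ with enough symmetry, the number $\si_n$ of $n$-step
SAWs from a vertex is $\mu^{n+o(n)}$, where $\mu=\mu(G)$ is the
\emph{connective constant}; see \cite{GLrev,MS}. This number can seldom be
calculated, and one would like at least to know how it responds to a change in $G$.

Grimmett and Li \cite{GL14} proved two results of this kind for transitive graphs.
The first is that $\mu$ increases strictly when edges are added, provided
the new edges are invariant under a group with the `finite coset property'. The second is
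that $\mu$ decreases strictly on taking a quotient by a normal subgroup of a transitive group,
subject to a condition on the `type' of the subgroup. They asked whether
the first holds whenever the enlarged graph is quasi-transitive, and whether the
second holds for every free action with a transitive quotient.
Their proofs give no bound on the change in $\mu$ that is uniform in the graph.

There are four main results here.
\begin{enumerate}
\item[1.] (Theorem \ref{thm:edge}) Deleting a relatively dense set of edges from a
quasi-transitive graph without dead ends lowers $\mu$ by an amount bounded below in terms of the
degree, the number of orbits, and the density. This answers the first question.
\item[2.] (Theorem \ref{thm:cover}) A similar uniform inequality holds for quotients by
free actions, and more generally for covering maps, when every vertex is close to another vertex of its fibre.
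This answers the second question.
\item[3.] (Theorem \ref{thm:normal}) For an arbitrary normal subgroup of a transitive group, we give a
necessary and sufficient condition for strict inequality. It holds whenever
$G$ has no cut-vertex.
\item[4.] (Theorem \ref{thm:HW}) Every infinite quasi-transitive graph satisfies
$\si_n\le\mu^ne^{C\sqrt n}$, with $C$ depending only on the degree and the number of orbits.
\end{enumerate}
For Cayley graphs of degree $\De$, these have the following consequences (Corollary \ref{cor:cayley}).
\begin{enumerate}
\item[5.] A further generator raises $\mu$ by at least $\eps(\De)>0$, whatever the group
and however long the generator is as a word in the old ones.
\item[6.] If the shortest new relation in an infinite quotient group has length $L$, the drop in $\mu$
lies between $\eps(\De,L)>0$ and $C(\De)/\sqrt L$.
\end{enumerate}
Our constants are not explicit, and we do not determine their orders of magnitude.

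As in \cite{GL14}, the starting point for strict inequality is the method of Kesten's pattern theorem
\cite{Kes}, \cite[Sect.\ 7.2]{MS}. We use it only to find many regions that a SAW visits during a
single short interval of time. The surgery performed in these regions needs no automorphisms, and
cut-vertices are handled separately by generating functions. Uniformity then follows by compactness,
once it is known that $\mu$ is continuous under local convergence of graphs.

That continuity was conjectured for transitive graphs by Benjamini \cite{Ben}, and it is the reason for the fourth result.
The bound of that result is due to Hammersley and Welsh \cite{HW} in the case of $\ZZ^d$.
Their bridge method was extended to graphs possessing a `graph height function'
by Grimmett and Li \cite{GLloc} and Lindorfer \cite{Lin}, yielding locality within such classes; see also \cite{SXZ}.
Some Cayley graphs have no height function \cite{GLam}. We show that, on a graph of fast growth,
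pieces of SAWs may instead be joined by means of random automorphisms. On a graph that grows slowly at even
one large scale, a real-valued height function is supplied by the structure theorem of Tessera and Tointon \cite{TT}.
That theorem plays a comparable part in the proof by Easo and Hutchcroft \cite{EH} of locality for percolation.

Among other related work, Martineau and Severo \cite{MaS} proved the percolation analogue of the second result, and
Grimmett \cite{G26} has recently proved a pattern theorem for graphs with a height function, using a renewal
argument of Hammersley. A version of that argument appears in Section \ref{sec:normal}.
Fine asymptotics for $\si_n$ are known for non-unimodular graphs \cite{Hut}, for free products \cite{GM}, and for many graphs
with more than one end \cite{LLP}.

Section \ref{sec:notation} contains notation, and the results are stated in Sections \ref{sec:results}
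and \ref{sec:cayley}. The proofs occupy Sections \ref{sec:HW}--\ref{sec:normal}.

\section{Notation and definitions}\label{sec:notation}

Graphs have bounded degree and no loops, but they may have parallel edges. We number the edges within each
parallel class, and automorphisms are required to respect the numbering. We write $d$ for graph-distance,
$B(v,r)$ for the ball with centre $v$ and radius $r$, and $\Ga_v$ for the stabilizer of $v$ in a group $\Ga$.
Let $\cQ(\De,k)$ be the class of infinite, connected graphs $G=(V,E)$ with degrees at most $\De$ such that $\Aut(G)$ has at most $k$
orbits on $V$. In such a graph, every ball of radius $k-1$ meets every orbit. A graph is \emph{quasi-transitive} if it
lies in some $\cQ(\De,k)$, and \emph{transitive} if we may take $k=1$.

A SAW $\pi=(\pi_0,\dots,\pi_n)$ has length $|\pi|=n$ and subwalks $\pi[s,t]$. It includes a choice of edges, although
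we sometimes identify it with its set of vertices. A family $\cW$ of finite SAWs is \emph{hereditary} if it is closed under taking subwalks.
Let $\si_n(v;\cW)$ count the $n$-step members of $\cW$ starting at $v$, and let $\si_n(\cW)=\sup_v\si_n(v;\cW)$.
For hereditary $\cW$ this sequence is submultiplicative, so that
\[
\mu(\cW):=\lim_{n\to\infty}\si_n(\cW)^{1/n}=\inf_{n\ge1}\si_n(\cW)^{1/n}
\]
exists, and is either $0$ or at least $1$. When $\cW$ comprises all SAWs on $G$, we write $\si_n(G)$ and $\mu(G)$.
For quasi-transitive $G$, this is the usual connective constant \cite{Ham}.
The \emph{weight at $z$} of a set of walks is the sum of $z^{|\pi|}$ over its members.

\begin{lemma}\label{lem:root}
Let $\cW$ be hereditary.
\begin{enumerate}
\item[(a)] If $0<\theta<\mu(\cW)$ and $N\ge1$, there exists $v$ such that $\si_n(v;\cW)>\theta^n$ for $1\le n\le N$.
\item[(b)] If $z>0$ and $S:=\sup_v\sum_n\si_n(v;\cW)z^n<\infty$, then $\mu(\cW)<1/z$.
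\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, each $v$ has some $j\in[1,N]$ such that $\si_n(v;\cW)\le\theta^j\si_{n-j}(\cW)$ for all $n\ge N$. By induction
$\si_n(\cW)=O(\theta^n)$, which is impossible. For (b), let $N\ge\max\{2S,1\}$. Each $v$ has some $n\in[1,N]$ with
$\si_n(v;\cW)z^n\le\frac12$, and so $\mu(\cW)\le2^{-1/N}/z$ by (a).
\end{proof}

A \emph{branch} of a connected graph $G$ is a pair $(v,K)$, where $v$ is a cut-vertex, called the \emph{root}, and $K$ is (the vertex-set of) a component of $G-v$.
A SAW is \emph{in} this branch if it starts at $v$ and its other vertices lie in $K$. The branch is a \emph{dead end} if $K$ is finite.

A transitive graph has no dead end. Indeed, suppose $(v,K)$ is one, and let $u\in K$. The infinite set $V\setminus K$ is connected in $G-u$, so
every finite component of $G-u$ is a proper subset of $K$. This is impossible, since $G-u$ is isomorphic to $G-v$.

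\section{Strict inequalities for quasi-transitive graphs}\label{sec:results}

\subsection{Deletion and addition of edges}

A set $D$ of edges is \emph{$R$-dense} if every vertex is within distance $R$ of an endpoint of some edge of $D$.
No symmetry is required of $D$, and the graph $G-D$ need not be connected.

\begin{theorem}\label{thm:edge}
There exists $\eps=\eps(\De,k,R)>0$ such that, if $G\in\cQ(\De,k)$ has no dead end and $D$ is an $R$-dense set of its edges, then
\[
\mu(G-D)\le\mu(G)-\eps.
\]
\end{theorem}

The conclusion fails for every quasi-transitive graph with a dead end $(v,K)$. To see this, let $D$ consist of the images under $\Aut(G)$ of
the edges meeting $K$. This set is $k$-dense, and a SAW can use it only during its first and last $|K|$ steps. Hence $\mu(G-D)=\mu(G)$.

Next is the answer to the question posed in \cite[Sect.\ 3.2]{GL14}.

\begin{corollary}\label{cor:add}
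Let $G=(V,E)$ be transitive, and let $\ol G=(V,\ol E)\in\cQ(\De,k)$, where $E$ is a proper subset of $\ol E$.
Then $\mu(\ol G)\ge\mu(G)+\eps$ for some $\eps=\eps(\De,k)>0$.
\end{corollary}

\begin{proof}
Since $G$ has no dead end, neither has $\ol G$. The endpoints of new edges are the vertices whose degree in $\ol G$ exceeds the degree of $G$.
They form a non-empty $\Aut(\ol G)$-invariant set, so $\ol E\setminus E$ is $k$-dense in $\ol G$.
\end{proof}

\subsection{Quotient graphs}

For a partition $\cP$ of $V$, let $\cW_\cP$ be the family of SAWs that visit no class twice. Suppose $\cP$ consists of the orbits of a group $\cA\le\Aut(G)$.
The directed quotient graph $G/\cA$ of \cite[Sect.\ 3.4]{GL14} has one edge from $\cA v$ to $\cA w$ for each edge of $G$ from $v$ to $\cA w$.
Its SAWs from $\cA v$ correspond bijectively to the members of $\cW_\cP$ from $v$, and thus
$\mu(G/\cA)=\mu(\cW_\cP)$.

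We call $\cP$ \emph{symmetric} if, for any two distinct classes, the edges between them form a regular bipartite graph (possibly of degree $0$).
Examples are the fibres of a covering map, and the orbits of a group that acts freely on $V$. Borrowing a term from \cite{MaS}, we call $\cP$ \emph{$L$-tame}
if every vertex is within distance $L$ of another vertex of its class.

\begin{theorem}\label{thm:cover}
There exists $\eps=\eps(\De,k,L)>0$ such that, if $G\in\cQ(\De,k)$ and $\cP$ is a symmetric, $L$-tame partition of its vertices, then
\[
\mu(\cW_\cP)\le\mu(G)-\eps.
\]
\end{theorem}

This answers the question of \cite[Sect.\ 3.6]{GL14}, by removing the condition on cycles from \cite[Thm 3.12]{GL14}.

\begin{corollary}\label{cor:free}
Let $G$ be transitive, and let $\cA$ be a non-trivial subgroup of $\Aut(G)$ that acts freely on $V$. If $G/\cA$ is transitive, then $\mu(G/\cA)<\mu(G)$.
\end{corollary}

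\begin{proof}
Only tameness needs checking (compare \cite{MaS}). Choose $r$ such that some ball of radius $r$ contains two vertices of one orbit. The $r$-balls of $G/\cA$
are the images of those of $G$, and in each graph they have constant size. Therefore, every $B(v,r)$ contains a pair $u$, $au$ with $a\in\cA\setminus\{1\}$,
whence $0<d(v,av)\le2r$.
\end{proof}

Without symmetry, there can be equality. The next theorem replaces the sufficient conditions of \cite[Thm 3.8]{GL14} by an exact one.

\begin{theorem}\label{thm:normal}
Let $G$ be an infinite, connected, simple graph on which $\Ga\le\Aut(G)$ acts transitively, and let $\cA$ be a non-trivial normal subgroup of $\Ga$.
Then $\mu(G/\cA)=\mu(G)$ if and only if $G$ has a branch in which no SAW visits an orbit of $\cA$ twice.
In particular, $\mu(G/\cA)<\mu(G)$ if $G$ has no cut-vertex.
\end{theorem}

\begin{example}
Let $T$ be the $3$-regular tree with a distinguished end, and let $\cA$ consist of the automorphisms that fix this end and preserve every generation.
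The descendants of a child of $v$ (including that child) form a branch at $v$ as in the theorem, and we recover the equality $\mu(T/\cA)=\mu(T)$ of \cite[Example 3.9]{GL14}.
Now let $\cA$ act on the first coordinate of $G=T\times\ZZ$. This action has type $2$, and $|\partial v\cap\cA w|=1$ when $w$ is the parent of $v$.
Moreover, each $a\in\cA$ fixes some vertex of every path from $v$ to $av$. Neither condition of \cite[Thm 3.8(b)]{GL14} holds, but
Theorem \ref{thm:normal} gives $\mu(G/\cA)<\mu(G)$.
\end{example}

\subsection{The Hammersley--Welsh bound}

\begin{theorem}\label{thm:HW}
There exists $C=C(\De,k)$ such that, for $G\in\cQ(\De,k)$,
\begin{equation}\label{eq:HW}
\mu(G)^n\le\si_n(G)\le\mu(G)^ne^{C\sqrt n},\qquad n\ge1.
\end{equation}
\end{theorem}

Locality is an immediate consequence.

\begin{corollary}\label{cor:local}
If $G,G'\in\cQ(\De,1)$ have isomorphic rooted balls of radius $n$, then $|\log\mu(G)-\log\mu(G')|\le C(\De,1)/\sqrt n$.
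\end{corollary}

A further consequence is that the sequence $\si_n^{1/n}e^{-C/\sqrt n}$ approximates $\mu$ from below. Thus the approximating sequence assumed in \cite[Thm 3.11]{GL14}
exists whenever the $\si_n$ can be computed.

\section{Strict inequalities for Cayley graphs}\label{sec:cayley}

Let $\cG$ be an infinite group, and let $S=S^{-1}\not\ni1$ be a generating set of size $\De$. Write $G(\cG,S)$ for the simple Cayley graph. The following is a uniform version of the two
corollaries of \cite[Sect.\ 4]{GL14}.

\begin{corollary}\label{cor:cayley}
Let $G=G(\cG,S)$.
\begin{enumerate}
\item[(a)] If $w\in\cG\setminus(S\cup\{1\})$ and $\ol G=G(\cG,S\cup\{w,w^{-1}\})$, then $\mu(\ol G)-\mu(G)\ge\eps(\De)>0$.
\item[(b)] Let $\cA$ be a non-trivial normal subgroup of infinite index, whose shortest element other than $1$ has word-length $L$. The simple Cayley graph $G'$ of $\cG/\cA$
with respect to the image of $S$ satisfies
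\[
0<\eps(\De,L)\le\mu(G)-\mu(G')\le C(\De)/\sqrt L.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is Corollary \ref{cor:add} with $k=1$. In (b), the cosets of $\cA$ form a symmetric, $L$-tame partition, and $\mu(G')\le\mu(G/\cA)$.
The lower bound holds by Theorem \ref{thm:cover}. The balls of $G$ and $G'$ with radius $n$ are isomorphic when $2n+1<L$, and the upper bound holds by Corollary \ref{cor:local}.
\end{proof}

The upper bound shows that $\eps$ must depend on $L$. We do not know whether one may take $\eps(\De,L)=e^{-C(\De)L}$.

\section{Proof of Theorem \ref{thm:HW}}\label{sec:HW}

Let $G\in\cQ(\De,k)$, $\mu=\mu(G)$, and $\si_n=\si_n(G)$. Only the upper bound of \eqref{eq:HW} needs proof.
In this section, $C$ denotes a constant that depends on $\De$ and $k$ only and may change from line to line.
Weights are taken at $z=1/\mu\in[1/\De,1]$. Since $\si_nz^n=e^{o(n)}$, we have for fixed $\ell$ that
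\begin{equation}\label{eq:subexp}
\sum_{n\le j\ell}\si_nz^n=e^{o(j)}\qquad\text{as }j\to\infty.
\end{equation}

\subsection{Graphs with a height}\label{sec:height}

A \emph{height pair} $(\Lambda,\phi)$ comprises a group $\Lambda\le\Aut(G)$ and a non-zero homomorphism $\phi:\Lambda\to\RR$ that vanishes on every vertex-stabilizer.

\begin{proposition}\label{prop:height}
If $G$ has a height pair in which $\Lambda$ has at most $k$ orbits, then \eqref{eq:HW} holds with $C=C(\De,k)$.
\end{proposition}

We adapt the decomposition of \cite{HW,GLloc,Lin}. Heights are now real, and a vertex need not have a higher neighbour.

Let $T$ be a connected set containing exactly one vertex of each $\Lambda$-orbit, and define the \emph{height} by $h(gx)=\phi(g)$ for $g\in\Lambda$, $x\in T$.
Then $h(gv)=h(v)+\phi(g)$ for all $v$. Rescale $\phi$ so that the greatest difference in height along an edge is $1$. A walk is \emph{flat} if $h$ is constant on it.
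By moving within an image of $T$, any vertex is joined to any $\Lambda$-orbit by a flat SAW with fewer than $k$ steps.
Consequently, each vertex is the start of an \emph{up-path}, by which we mean a SAW with at most $k$ steps that is flat except for its last step, which raises $h$ by exactly $1$.
The same holds for \emph{down-paths}.

An \emph{upward bridge} is a SAW whose first vertex is its unique lowest and whose last vertex is its unique highest.
An \emph{upward core} is a SAW that can be prolonged to an upward bridge by attaching a down-path at its first vertex and an up-path at its last.
Downward bridges and cores are the reversals of these. A core has \emph{class} $w\in\{0,1,\dots\}$ if the absolute difference between the heights of its endpoints lies in $(w-1,w+1)$.
A core has at most two classes, and one of class $w$ has at least $w$ steps. Let $b_w(\cW)$ be the supremum over $v$ of the weight of the cores of class $w$ in $\cW$ that start at $v$.

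\begin{lemma}\label{lem:decomp}
For hereditary $\cW$, $v\in V$, and $\theta\in(0,1]$,
\[
\sum_n\si_n(v;\cW)(\theta z)^n\le C\prod_{w\ge0}\bigl(1+\theta^wb_w(\cW)\bigr)^C.
\]
\end{lemma}

\begin{proof}
The \emph{level} of a vertex $x$ is $\lfloor h(x)\rfloor$, and the \emph{span} of a SAW is the difference between its top and bottom levels.
An \emph{upper exit} of a SAW $\pi$ is a vertex on its top level from which some up-path meets $\pi$ nowhere else. Lower exits are defined likewise.
Fix an up-path $U_x$ from each $x$. If $x$ is a vertex on the top level of $\pi$, then the last vertex of $\pi$ along $U_x$ is an upper exit.

Let $\pi^0$ be a SAW that starts at one of its lower exits. We construct $\pi^1,\pi^2,\dots$ such that $\pi^i$ starts at one of its lower exits for even $i$, and at one of its upper exits for odd $i$.
Call an exit of $\pi^i$ of the other kind \emph{admissible} if either $\pi^i$ has positive span, or the exit is at distance greater than $2k$ from the start of $\pi^i$.
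If there is an admissible exit, cut $\pi^i$ at the last one, and let $\pi^{i+1}$ be the part after the cut. The part before the cut has at least one step.
It is a core whose class is the span of $\pi^i$, since admissibility makes the two attached paths disjoint.
If there is no admissible exit, we stop. In that case $\pi^i$ has span $0$ and lies within distance $3k$ of its start.

The spans are non-increasing, and we claim that no value occurs more than $C$ times. Suppose $\pi^i,\dots,\pi^{i+2k+2}$ all have span $w$, and let $x$ be a vertex on the top level of the last of them.
For each of the $k$ or more even $j\in[i,i+2k]$, let $y_j$ be the last vertex of $\pi^j$ along $U_x$. If $y_j$ is admissible for $\pi^j$, it does not belong to $\pi^{j+2}$.
Since $U_x$ has at most $k-1$ vertices other than $x$ on this level, some $y_j$ is inadmissible. Thus $w=0$, and $x$ is within distance $3k$ of the start of $\pi^j$.
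As $x$ was arbitrary, $\pi^{i+2k+2}$ has at most $C$ vertices, and at most $C$ further cuts are made. This proves the claim.

Any SAW, cut at a lower exit, gives two walks of the type of $\pi^0$, one of which is read backwards. It is therefore a concatenation of a walk with at most $C$ steps,
a run of cores with non-decreasing classes, a run of cores with non-increasing classes, and a walk with at most $C$ steps. Each class occurs at most $C$ times in each run.
Sum over the pieces in order, using $1+t+\dots+t^C\le(1+t)^C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
Let $\cW$ comprise all SAWs. We show that $b_w(\cW)\le C$. Let $\cB$ be a finite set of upward cores of class $w$ from a vertex $x$, with weight $b$, and fix a prolongation of each.
Given $\beta_1,\dots,\beta_j\in\cB$, build a walk $\om$ from $x$ in $j$ stages. At stage $i$, follow a flat SAW with fewer than $k$ steps to the $\Lambda$-orbit of the start of the prolonged $\beta_i$,
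and then follow a $\Lambda$-image of this bridge. The flat SAW and the element of $\Lambda$ are chosen by a fixed rule from the current vertex and the start of the bridge.
By considering heights, $\om$ is a SAW, and stage $i$ has at most $|\beta_i|+3k$ steps.

Suppose $\om$ and the starting vertex $u$ of a stage are known. The stage ends at a time $t$ such that the step to $\om_t$ raises $h$ by $1$, no later vertex is lower than $\om_t$, and
$h(\om_t)-h(u)\in(w+1,w+3)$. The heights at two such times differ by at least $1$, so there are at most two candidates for $t$. Given $t$, there are at most $C$ possibilities for the core.
Each $\om$ therefore arises at most $C^j$ times, and $(z^{3k}b/C)^j\le e^{o(j)}$ by \eqref{eq:subexp}. Thus $b\le C\De^{3k}$. Downward cores are treated in the same way.

Lemma \ref{lem:decomp} now gives $\si_n(\theta z)^n\le Ce^{C/(1-\theta)}$, and we take $\theta=e^{-1/\sqrt n}$.
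\end{proof}

\subsection{Unimodular graphs of fast growth}\label{sec:fast}

Let $\Ga=\Aut(G)$, fix a vertex $o$, and let $O=\Ga o$.

\begin{proposition}\label{prop:fast}
Suppose $\Ga$ is unimodular and, for constants $c>0$ and $r_0$ depending on $\De$ and $k$ only,
\begin{equation}\label{eq:growth}
|B(v,r)\cap O|\ge cr^{21},\qquad v\in V,\ r\ge r_0.
\end{equation}
Then \eqref{eq:HW} holds with $C=C(\De,k)$.
\end{proposition}

The plan is to show that $\si_n$ is nearly supermultiplicative. A SAW is repeatedly cut, and its final part moved by an automorphism, until its last vertex is accessible from many places.
Two such walks can then be joined. (Accessibility is a quantitative relative of the extendability studied in \cite{GHP}.)

We use the following standard facts; see \cite[Sect.\ 8.2]{LP}. Let $\nu$ be the Haar measure on $\Ga$ with $\nu(\Ga_o)=1$. The number $\nu(\Ga_v)$ is constant on orbits, and equals $|\Ga_vo|/|\Ga_ov|$.
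It therefore lies in $[1/M,M]$, where $M=\De^k$. In particular,
\begin{equation}\label{eq:coset}
\nu\{g:gx=y\}\le M,\qquad x,y\in V,
\end{equation}
and this measure is $1$ when $x,y\in O$. Let $V_0$ contain one vertex of each orbit. The mass-transport principle states that, for $f\ge0$ invariant under the diagonal action of $\Ga$,
\begin{equation}\label{eq:MTP}
\sum_{v\in V_0}\frac1{\nu(\Ga_v)}\sum_yf(v,y)=\sum_{v\in V_0}\frac1{\nu(\Ga_v)}\sum_xf(x,v).
\end{equation}

Let $n$ be large in terms of $\De$ and $k$, and put $r=\lceil n^{1/5}\rceil$ and $N=n^3$. A vertex $x$ of a SAW $\pi$ is \emph{exposed} (in $\pi$) if at least $N$ vertices of $O$ are endpoints of
SAWs from $x$ that have at most $r$ steps and meet $\pi$ only at $x$. Such a vertex is exposed in every subwalk containing it.

Exposed vertices will be found by averaging over geodesics, in the manner of \cite{CSC}. Let $P_x$ be a uniformly random geodesic from $x$ to a uniformly random vertex of $B(x,r)\cap O$, and let
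$f(x,y)=\PP(y\in P_x)$. This function is invariant, and by \eqref{eq:MTP},
\begin{equation}\label{eq:flow}
\sum_yf(x,y)\le r+1,\qquad\sum_xf(x,y)\le\kappa r,\qquad\text{where }\kappa=2kM^2.
\end{equation}

Let $\alpha$, $\beta$ be SAWs with at most $2n$ steps each, such that the last vertex of $\alpha$ is exposed in $\alpha$, and the first vertex of $\beta$ is exposed in $\beta$.
A \emph{join} of $\alpha$ and $\beta$ is a SAW consisting of $\alpha$, followed by a link with between $1$ and $2r$ steps, followed by $g\beta$, where $g\in\Ga$ satisfies
\begin{equation}\label{eq:good}
\sum_{a\in\alpha}\sum_{b\in\beta}f(gb,a)\le1.
\end{equation}

\begin{lemma}\label{lem:join}
Fix $\alpha$, and let $\cB$ be a set of walks $\beta$ as above, with a common length and a common first vertex. There are at least $|\cB|$ distinct joins of $\alpha$ with members of $\cB$.
\end{lemma}

\begin{proof}
Call $g$ \emph{good} for $\beta$ if it occurs in some join of $\alpha$ and $\beta$. Choose $N$ vertices $u\in O$, with paths $Q_u$, that witness the exposure of the end of $\alpha$, and
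$N$ vertices $u'\in O$, with paths $Q'_{u'}$, that witness the exposure of the start of $\beta$. Pick $u$ and $u'$ uniformly and independently, and then pick $g$ according to the restriction of $\nu$ to $\{g:gu'=u\}$.
The law of $g$ has density at most $1/N$ with respect to $\nu$. For fixed vertices $a$, $b$, by \eqref{eq:coset},
\[
\PP(gb=a\mid u')=\frac1N\sum_u\nu\{g:gu'=u,\ gb=a\}\le\frac MN,
\]
and similarly $\PP(gb=a\mid u)\le M/N$. Conditioning on $u'$ and on $u$ in turn, we find that the probability that either $\alpha$ meets $g(\beta\cup Q'_{u'})$, or $Q_u$ meets $g\beta$, is at most $Cn^2/N$.
When neither event occurs, a link is obtained by erasing loops from $Q_u$ followed by the reversal of $gQ'_{u'}$. The mean of the left side of \eqref{eq:good} is
\[
\sum_{a\in\alpha}\sum_{b\in\beta}\sum_yf(b,y)\PP(gy=a)\le Cn^2r/N.
\]
For large $n$, therefore, $g$ is good with probability at least $\frac12$, and the good elements have $\nu$-measure at least $N/2\ge M$.

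Let $y$ be the common first vertex, and let $\cB'$ be the set of walks $g\beta$ with $\beta\in\cB$ and $g$ good for $\beta$. For given $\beta'$, the sets $\{g:g\beta=\beta'\}$ are disjoint as $\beta$ varies. Hence
\[
M|\cB|\le\sum_{\beta'\in\cB'}\sum_{\beta\in\cB}\nu\{g:g\beta=\beta'\}\le\sum_{\beta'\in\cB'}\nu\{g:gy=\beta'_0\}\le M|\cB'|.
\]
Distinct members of $\cB'$ give distinct joins.
\end{proof}

\begin{lemma}\label{lem:expose}
Every SAW $\om$ with at most $3n$ vertices has an exposed vertex. If, in addition, $\om$ is a join of $\alpha$ and $\beta$, and $s:=|\beta|\ge12\kappa r^2$, then $\om$ has an exposed vertex
that is followed by at most $\rho s$ steps, where $\rho=1-1/(4\kappa r)$.
\end{lemma}

\begin{proof}
For $x\in\om$, let $Y_x$ be the last vertex of $\om$ along $P_x$. If $Y_x$ is not exposed, the endpoint of $P_x$ lies in a deterministic set of size at most $3nN=3n^4$.
By \eqref{eq:growth}, this has probability at most $\frac14$, and the first claim follows.

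Let $g\beta$ be the final part of the join. By \eqref{eq:flow} and \eqref{eq:good}, the mean number of $x\in g\beta$ such that $P_x$ meets $\om\setminus g\beta$ is at most $1+2\kappa r^2$.
The mean number of $x\in g\beta$ such that $Y_x$ is exposed and lies in $g\beta$ is thus at least $\frac34s-1-2\kappa r^2\ge\frac12s$.
By \eqref{eq:flow}, each vertex equals $Y_x$ for at most $\kappa r$ values of $x$ on average. Therefore, $g\beta$ contains at least $s/(2\kappa r)$ exposed vertices of $\om$,
and the last is followed by at most $s+1-s/(2\kappa r)\le\rho s$ steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fast}]
Let $e(\ell,s)$ be the number of $\ell$-step SAWs that start in $V_0$ and have an exposed vertex followed by at most $s$ steps. By Lemma \ref{lem:expose}, $e(n,n)\ge\si_n$.

Let $\ell\le2n$ and $s\ge24\kappa r^2$. A walk counted in $e(\ell,s)$ but not in $e(\ell,\rho s)$ splits at its last exposed vertex into parts $\alpha$, $\beta$ with $12\kappa r^2\le|\beta|\le s$.
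For each of the at most $2n$ values of $|\beta|$, apply Lemma \ref{lem:join} to every $\alpha$. By Lemma \ref{lem:expose},
\[
e(\ell,s)\le e(\ell,\rho s)+2n\sum_{j=1}^{2r}e(\ell+j,\rho s)\le5nr\max_{0\le j\le2r}e(\ell+j,\rho s).
\]
Starting from $\ell=s=n$, we reach $s<24\kappa r^2$ after at most $Cr\log n$ iterations, during which $\ell\le n+Cr^2\log n\le2n$.
Now delete the steps that follow the last exposed vertex; this operation is at most $e^{Cr^2}$-to-one. Since $\log n\le Cr$, we obtain $\ell\le2n$ such that
\[
|\ell-n|\le Cr^2\log n,\qquad e(\ell,0)\ge\si_ne^{-Cr^2\log n}.
\]
Apply \eqref{eq:MTP} to the number of $\ell$-step SAWs from $x$ to $y$ whose last vertex is exposed, and reverse the walks. We find a vertex at which start at least $e(\ell,0)/(kM^2)$ SAWs
of length $\ell$ with exposed first vertex. By Lemma \ref{lem:join},
\[
k\sum_{j=1}^{2r}\si_{2\ell+j}\ge\frac{e(\ell,0)^2}{kM^2}.
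\]
Write $F(n)=\log(\si_n\mu^{-n})$, and note that $r^2\log n=o(\sqrt n)$. We have shown that, for $n\ge C$, there exists $n'$ with
\[
|n'-2n|\le\sqrt n,\qquad F(n)\le\tfrac12F(n')+\tfrac12\sqrt n.
\]
Let $n_0=n$ and $n_{i+1}=n_i'$. Then $n_i\to\infty$ and $n_i\le3^in$, so that $\sum_i2^{-i}\sqrt{n_i}\le8\sqrt n$. It follows that $2^{-i}n_i$ is bounded.
Since $F(n_i)=o(n_i)$, we have $2^{-i}F(n_i)\to0$, and hence $F(n)\le4\sqrt n$. For $n<C$, use $\si_n\le\De^n$.
\end{proof}

\subsection{Conclusion of the proof}

The following is contained in \cite[Cor.\ 2.4]{TT}, taken with $d=21$ and $\lambda=\frac12$. It rests on the classification of approximate groups \cite{BGT}.

\begin{theorem}[Tessera and Tointon]\label{thm:TT}
There exist absolute constants $j_0$ and $J$ as follows. Let $Y$ be a connected, locally finite, simple graph, and let $\Ga'\le\Aut(Y)$ be transitive.
Suppose that, for some $j\ge j_0$, the balls of radius $j$ have at most $j^{21}$ vertices. Then $\Ga'$ has a normal subgroup $H$ with finite orbits such that $\Ga'/H$ is finitely generated,
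has a nilpotent subgroup of index at most $J$, and acts on the set of $H$-orbits with finite stabilizers.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:HW}]
If $\Ga=\Aut(G)$ is not unimodular, the logarithm $\phi$ of its modular function vanishes on the vertex-stabilizers, since they are compact. Thus $(\Ga,\phi)$ is a height pair, and
Proposition \ref{prop:height} applies.

Suppose $\Ga$ is unimodular. Form a simple graph $Y$ on $O$ by joining distinct vertices whose distance in $G$ is at most $2k-1$. It is infinite, connected, and locally finite, and $\Ga$ induces a transitive group $\Ga'\le\Aut(Y)$.
If the $j$-balls of $Y$ have more than $j^{21}$ vertices for every $j\ge j_0$, then \eqref{eq:growth} holds with $c=(4k)^{-21}$ and some $r_0=r_0(k)$, and Proposition \ref{prop:fast} applies.

Otherwise, Theorem \ref{thm:TT} applies. The nilpotent subgroup is infinite and finitely generated, and so it has a homomorphism onto $\ZZ$.
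Let $\Lambda$ be its preimage in $\Ga$, and $\phi:\Lambda\to\ZZ$ the induced map. For $v\in V$, the group $\Lambda_v\cap\Lambda_o$ has finite index in $\Lambda_v$ and finite image in $\Ga'/H$.
Hence $\phi(\Lambda_v)$ is finite, and therefore trivial. So $(\Lambda,\phi)$ is a height pair with at most $kJ$ orbits, and we use Proposition \ref{prop:height} with $kJ$ in place of $k$.
\end{proof}

\section{Proofs of Theorems \ref{thm:edge} and \ref{thm:cover}}\label{sec:strict}

We first prove the strict inequalities for a single graph. Uniformity is deduced in Section \ref{sec:unif}.

\subsection{Isolated sites}

Let $Q$ be a graph with degrees at most $\De$. For each edge $e$, let $C_e$ be a set of vertices that contains both endpoints of $e$ and lies within distance $L$ of them.
An \emph{$m$-site} of a SAW $\pi$ is a pair $(I,e)$, where $I$ is an $m$-step subwalk of $\pi$ and $e$ is an edge of $I$, such that $\pi\cap C_e\subseteq I$. Its \emph{region} is $I\cup C_e$.
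The next lemma is the part of Kesten's argument \cite{Kes} that we need.

\begin{lemma}\label{lem:sites}
Let $\cW$ be a hereditary family on $Q$ with $\la:=\mu(\cW)\ge1$. There exist $m$ and $a>0$ such that, for all large multiples $n$ of $m$, at least $\frac12\la^n$ of the $n$-step walks of $\cW$ from some one vertex
possess $\lfloor an\rfloor$ $m$-sites with pairwise disjoint regions.
\end{lemma}

\begin{proof}
Let $\cW_j$ comprise the walks of $\cW$ that visit at most $j$ vertices of $C_e$, for each edge $e$ that they traverse. These families are hereditary, $\mu(\cW_1)=0$, and $\cW_j=\cW$ for large $j$.
Take the least $j$ with $\mu(\cW_j)=\la$, and then $m$ with $\si_m(\cW_{j-1})\le\frac12\la^m$. Let $n=qm$, and choose a vertex at which start at least $\la^n$ walks of $\cW_j$ of length $n$.

Divide each such walk $\pi$ into $q$ subwalks of length $m$, and call a subwalk $I$ \emph{full} if $I\notin\cW_{j-1}$. A full $I$ has an edge $e$ with $|I\cap C_e|\ge j\ge|\pi\cap C_e|$, so that $(I,e)$ is an $m$-site.
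The number of $\pi$ with at most $\delta q$ full subwalks is no greater than
\[
\sum_{i\le\delta q}\binom qi\De^{mi}\bigl(\tfrac12\la^m\bigr)^{q-i},
\]
which is less than $\frac12\la^n$ for small $\delta>0$ and large $q$. In each remaining walk, select greedily full subwalks whose first vertices are at mutual distance greater than $2(m+L)$.
Their regions are disjoint, and each selection excludes boundedly many others.
\end{proof}

\begin{proposition}\label{prop:cycle}
Let $G$ be infinite and connected, and let $D\subseteq E$. If every edge outside $D$ lies in a cycle of length at most $L$ that contains an edge of $D$, then $\mu(G-D)<\mu(G)$.
\end{proposition}

\begin{proof}
We may assume $\la:=\mu(G-D)\ge1$. Apply Lemma \ref{lem:sites} with $Q=G$, with $\cW$ the family of SAWs avoiding $D$, and with $C_e$ the vertex-set of the given cycle when $e\notin D$ (and the pair of endpoints of $e$ otherwise).
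For each walk $\pi$ so obtained, fix its $\lfloor an\rfloor$ sites.

At a site $(I,e)$, the cycle meets $\pi$ in two or more vertices, all in $I$. It therefore has an arc through an edge of $D$, with distinct endpoints in $I$ and no other vertex in $\pi$.
Substitute this arc for the part of $I$ between its endpoints. This turns $I$ into a \emph{detour}, which has at most $M:=m+L$ steps and stays in the region of the site. Call a step \emph{marked} if it uses an edge of $D$.

Making the detours at a set $S$ of $s$ sites gives a SAW $\om$ with at most $n+Ms$ steps. Every detour contains a marked step, and there are no marked steps elsewhere. To recover $(\pi,S)$ from $\om$,
it suffices to specify one marked step in each detour, the two ends of each detour, and the subwalks $I$ that were replaced. This can be done in at most $A^s$ ways, where $A=2^MM^2\De^m$. Hence,
\begin{equation}\label{eq:count}
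\tfrac12\la^n\binom{\lfloor an\rfloor}s\le A^s\sum_{\ell\le n+Ms}\si_\ell(G).
\end{equation}
Take $s=\lfloor\delta\lfloor an\rfloor\rfloor$ with $0<\delta<1$, so that the binomial coefficient is at least $\delta^{-s}$. On taking $n$th roots and letting $n\to\infty$, we find that
$\mu(G)/\la\ge(\delta A\mu(G)^M)^{-a\delta}$. This exceeds $1$ for small $\delta$.
\end{proof}

\subsection{Symmetric partitions}

\begin{proposition}\label{prop:cover}
If $G$ is infinite and connected, and $\cP$ is symmetric and $L$-tame, then $\mu(\cW_\cP)<\mu(G)$.
\end{proposition}

\begin{proof}
By K\"onig's theorem, the edges between any two distinct classes may be split into perfect matchings. Let $Q$ be the graph whose vertices are the classes and whose edges are these matchings.
A walk on $Q$ has a unique lift to $G$ from each vertex of its initial class. The lifts of a SAW are pairwise disjoint, and they cover the classes that it visits.
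In particular, $\mu(Q)=\mu(\cW_\cP)$, and we may assume this is at least $1$. Apply Lemma \ref{lem:sites} to all SAWs on $Q$, with $C_e$ the ball of radius $L$ about one endpoint $F_e$ of $e$.

Let $(I,e)$ be a site, and let $I^1$ be any lift of $I$. We claim there is a SAW on $G$, from the first vertex of $I^1$ to the last class of $I$, that has at most $M:=2m+2L$ steps,
visits only classes in the region of the site, and visits some class twice.

Take a path with at most $L$ steps from the vertex of $I^1$ in $F_e$ to another vertex of $F_e$. Its classes lie in $C_e$. Let $I^1_s$ be its last vertex in $I^1$, and let $\eta$ be its continuation from there
until it next enters a class of $I$. Then $\eta$ ends at a vertex $I^2_t$ of a lift $I^2\ne I^1$. The walk
\[
I^1[0,s],\quad\eta,\quad I^2[t,m]
\]
is a SAW. It proves the claim if $t\le s$, or if $\eta$ visits some class twice. Suppose neither holds. Then $\eta$ is a lift of a SAW on $Q$. The lift $\eta'$ of this SAW from $I^2_s$ is disjoint from $\eta$,
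and therefore ends at the vertex $I^3_t$ of a lift $I^3\ne I^2$. We take
\[
I^1[0,s],\quad\eta,\quad\text{the reversal of }I^2[s,t],\quad\eta',\quad I^3[t,m].
\]
This is a SAW, because $I^2$ is disjoint from $I^1$ and $I^3$, and because $I^1[0,s]$ and $I^3[t,m]$ occupy different classes. It visits the class $I_s$ twice, and the claim is proved.

Given $\pi$ and a set $S$ of its sites, lift $\pi$ from a fixed vertex. On arriving at a site in $S$, follow the above SAW as a detour, and resume lifting from its endpoint.
The regions are disjoint, and $\pi$ meets each only in its subwalk $I$, so the outcome $\om$ is a SAW. Outside the detours, $\om$ projects onto $\pi$.
Call a step of $\om$ \emph{marked} if it enters a class already visited. Every detour has a marked step, and there are none elsewhere. Thus \eqref{eq:count} holds with $\la=\mu(Q)$, and we conclude as before.
\end{proof}

\subsection{Cut-vertices}\label{sec:cut}

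Throughout this subsection, $G$ is quasi-transitive with no dead end, $\mu=\mu(G)$, and `image' means image under $\Aut(G)$. Constants may depend on $G$.
Recall that the edges are partitioned into \emph{blocks}, two distinct edges being in the same block if and only if they lie in a common cycle.
Pairs of edges at bounded distance fall into finitely many orbits. By Proposition \ref{prop:cycle}, therefore,
\begin{equation}\label{eq:block}
\begin{gathered}
\text{if every edge is within bounded distance of an edge of $D$}\\
\text{in the same block, then $\mu(G-D)<\mu$.}
\end{gathered}
\end{equation}

Assume for now that $G$ has a cut-vertex. Call $(v',K')$ a \emph{sub-branch} of $(v,K)$ if $K'\subseteq K$. If $v'\in K$, then every branch $(v',K')$ with $v\notin K'$ is a sub-branch of $(v,K)$.
Since $K$ is infinite, it contains an image of every vertex.

There are finitely many orbits of branches. Let $\cM$ be minimal among the non-empty families of branches that are closed under taking images and sub-branches. By minimality, every member of $\cM$ has an image of every other as a sub-branch,
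and the two roots may be taken within a fixed distance $L_0$. A cut-vertex $u$ of $G$ in a block $B$ is a \emph{gate} of $B$ if the branch at $u$ containing $B-u$ belongs to $\cM$.
The edges of $B$ at its gates are called \emph{gate edges}.

\begin{lemma}\label{lem:M}\mbox{}
\begin{enumerate}
\item[(a)] Every edge is within bounded distance of a gate edge of its block.
\item[(b)] If $(u,K)$ and $(u',K')$ are branches with $K\cap K'=\varnothing$, at least one belongs to $\cM$.
\item[(c)] Call $u$ an \emph{ancestor} of $x$ if there is a branch $(u,K)\notin\cM$ with $x\notin K\cup\{u\}$. No two ancestors of $x$ are at the same distance from $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(v,K_0)\in\cM$.

(a) Any block has an image $B$ that meets $K_0$, and so is contained in $K_0\cup\{v\}$. The vertex of $B$ nearest to $v$ is a gate of $B$.
The distance in question is thus a finite invariant function of the edge, and is therefore bounded.

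(b) Suppose $(u,K)\notin\cM$, and choose $g\in\Aut(G)$ with $gu\in K_0$. Since $(gu,gK)$ is not a sub-branch of $(v,K_0)$, we have $v\in gK$. Hence $gK'\subseteq V\setminus gK\subseteq K_0$, and $(u',K')\in\cM$.

(c) Let $u\ne u'$ be ancestors, with branches $(u,K)$ and $(u',K')$. If $u\notin K'$ and $u'\notin K$, then the connected set $K\cup\{u\}$ is disjoint from $K'$, contrary to (b).
So we may assume $u'\in K$, and then $u$ separates $x$ from $u'$.
\end{proof}

For $b\in\cM$, let $\Phi_b(z;\cW)$ be the weight at $z$ of the walks of $\cW$ in $b$ that have positive length and end at a cut-vertex.

\begin{lemma}\label{lem:reduce}
Let $\cW$ be hereditary and closed under reversal. If $\sup_{b\in\cM}\Phi_b(1/\mu;\cW)<\infty$, then $\mu(\cW)<\mu$.
\end{lemma}

\begin{proof}
Let $\cN$ be the family of SAWs using no gate edge. By \eqref{eq:block} and Lemma \ref{lem:M}(a), $\mu(\cN)<\mu$, so the weight at $1/\mu$ of the walks of $\cN$ from a vertex is bounded.
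Call a SAW \emph{descending} if, whenever it passes from one block to another, it does so at a gate of the second. Every SAW in a branch of $\cM$ is descending. The descending members of $\cW$ form a hereditary family $\cW'$.

Let $\pi\in\cW'$ have length $n$. Let $t$ be the first time at which $\pi$ leaves a gate of some block along an edge of that block, with $t=n$ if this never happens.
If a descending walk arrives at a gate of a block along an edge of that block, its next step is such a departure. Hence $\pi[0,t-1]\in\cN$ when $t\ge1$.
If $t<n$, then $\pi[t,n]$ is in a branch of $\cM$. Let $t'\ge t$ be the last time at which $\pi$ is at a cut-vertex. Then $\pi[t,t']$ either has length $0$ or is counted by some $\Phi_b$, and $\pi[t'+1,n]\in\cN$ when $t'<n$.
The weight at $1/\mu$ of the walks of $\cW'$ from a vertex is therefore bounded, and $\mu(\cW')<\mu$ by Lemma \ref{lem:root}(b).

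Now let $\pi\in\cW\setminus\cW'$, and let $t$ be the last time at which the descending condition fails. Then $\pi[t,n]\in\cW'$, and this subwalk is in a branch not belonging to $\cM$.
So $\pi_t$ is an ancestor of $\pi_0$. By Lemma \ref{lem:M}(b), the reversal of $\pi[0,t]$ is in a branch of $\cM$, and hence belongs to $\cW'$. By Lemma \ref{lem:M}(c),
\[
\si_n(\cW)\le\si_n(\cW')+\sum_{t=1}^{n-1}t\,\si_t(\cW')\si_{n-t}(\cW'),
\]
whence $\mu(\cW)\le\mu(\cW')<\mu$.
\end{proof}

\begin{corollary}\label{cor:branch}
The SAWs in any given branch have infinite weight at $1/\mu$.
\end{corollary}

\begin{proof}
We may choose $\cM$ to consist of images of sub-branches of the given branch. If the weight were finite, the same would hold for each of the finitely many orbits in $\cM$, as is seen by prefixing a geodesic between the roots.
Lemma \ref{lem:reduce}, applied to all SAWs, would give $\mu<\mu$.
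\end{proof}

\begin{proposition}\label{prop:edge}
If $G$ is quasi-transitive with no dead end, and $D$ is $R$-dense, then $\mu(G-D)<\mu(G)$.
\end{proposition}

\begin{proof}
If $G$ has no cut-vertex, it has only one block, and \eqref{eq:block} applies. Assume there is a cut-vertex, and let $\cW$ be the family of SAWs avoiding $D$.

We show first that there exists $L_1$ such that, in every branch $(v,K)$, some SAW with at most $L_1$ steps uses an edge of $D$ and ends at a cut-vertex.
Since $K$ has a vertex at distance $R+2$ from $v$, there exists $e\in D$ with both endpoints in $K\cap B(v,2R+3)$. Let $B$ be the block of $e$, and $u$ the vertex of $B$ nearest to $v$.
Then $B$ contains a cut-vertex $u'\ne u$ of $G$. For otherwise $B-u$ is a component of $G-u$, so that $B$ is infinite with at most one gate, contrary to Lemma \ref{lem:M}(a).
Being a block, $B$ contains a SAW from $u$ to $u'$ through $e$, and we precede this by a geodesic from $v$ to $u$. The bound $L_1$ exists because the possible pairs $(v,e)$ fall into finitely many orbits.

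Let $z<1/\mu$, and let $\chi_b\in[1,\infty)$ be the weight at $z$ of all SAWs in the branch $b$. We have $\chi_{b''}\ge z^{L_0}\chi_b$ for $b,b''\in\cM$.
Let $b=(v,K)\in\cM$, and let $\pi$ be a walk counted by $\Phi_b(z;\cW)$, ending at $y$. Choose a branch at $y$ not containing $v$, and extend $\pi$ by the above short SAW in this branch, ending at $y'$ say.
Choose a branch $b''$ at $y'$ not containing $y$. It belongs to $\cM$, and the walk so far meets it only at its root, so we may continue with any SAW in $b''$.

The result is a SAW in $b$, in which the first edge of $D$ is one of the $L_1$ steps following $\pi$. Each SAW in $b$ therefore arises at most $L_1$ times, and
\[
\Phi_b(z;\cW)\,z^{L_1}\,z^{L_0}\chi_b\le L_1\chi_b.
\]
Cancel $\chi_b$ and let $z\uparrow1/\mu$, to obtain $\Phi_b(1/\mu;\cW)\le L_1\mu^{L_0+L_1}$. The claim follows by Lemma \ref{lem:reduce}.
\end{proof}

\subsection{Uniformity}\label{sec:unif}

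\begin{proof}[Proofs of Theorems \ref{thm:edge} and \ref{thm:cover}]
Suppose one of the theorems is false. There are then $G_j\in\cQ(\De,k)$, with edge-sets $D_j$ or partitions $\cP_j$ satisfying its hypotheses for fixed $R$ or $L$, such that
$\mu(G_j)-\mu(\cW_j)\to0$. Here, $\cW_j$ is the family of SAWs avoiding $D_j$, or the family $\cW_{\cP_j}$. We may assume $\mu(G_j)\to\la\ge1$.
By Lemma \ref{lem:root}(a), for large $j$ there is a vertex $o_j$ with
\begin{equation}\label{eq:rootj}
\si_n(o_j;\cW_j)\ge\bigl(\mu(\cW_j)-j^{-1}\bigr)^n,\qquad1\le n\le j.
\end{equation}
Pass to a subsequence along which, for every $r$, the rooted ball $B(o_j,r)$ is eventually constant up to isomorphism, together with the restriction to it of $D_j$ or $\cP_j$.
The limit is an infinite, connected, rooted graph $(G,o)$, with an edge-set $D$ or a partition $\cP$, and a corresponding family $\cW$.

We have $G\in\cQ(\De,k)$. Indeed, if $k+1$ vertices were in different orbits, then by compactness the rooted balls of some radius about them would be pairwise non-isomorphic, and the same would hold in $G_j$ for large $j$.
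Every orbit meets the $k$-ball about the root, and so $\si_n(G)=\si_n(G_j)$ for fixed $n$ and large $j$. By Theorem \ref{thm:HW},
$\la^n\le\si_n(G)\le\la^ne^{C\sqrt n}$, and hence $\mu(G)=\la$.

A dead end of $G$, or a failure of $R$-density, symmetry, or $L$-tameness, would be witnessed within a finite ball, and would thus occur in $G_j$ for large $j$. So the limit satisfies the relevant hypotheses.
By \eqref{eq:rootj}, $\si_n(o;\cW)\ge\la^n$ for all $n$, and so $\mu(\cW)\ge\mu(G)$. This contradicts Proposition \ref{prop:edge} or Proposition \ref{prop:cover}.
\end{proof}

\section{Proof of Theorem \ref{thm:normal}}\label{sec:normal}

Let $\cP$ be the partition into $\cA$-orbits, $\cW=\cW_\cP$, and $\mu=\mu(G)$. By normality, $\cW$ is $\Ga$-invariant.
If all SAWs in some branch belong to $\cW$, then $\mu(\cW)=\mu$ by Corollary \ref{cor:branch}. We assume henceforth that
\begin{equation}\label{eq:nobranch}
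\text{in every branch, some SAW visits an orbit twice,}
\end{equation}
and we prove that $\mu(\cW)<\mu$.

There is a function $h:V\to\RR$ satisfying
\[
h(u)-h(v)=\log\frac{|\cA_uv|}{|\cA_vu|},\qquad u,v\in V;
\]
see \cite[Sect.\ 8.2]{LP}. The $\cA$-orbit of a directed edge $(u,v)$ has $|\cA_uv|$ members leaving $u$, and $|\cA_vu|$ members entering $v$. If $h$ is constant, $\cP$ is therefore symmetric (as in \cite[Lemma 3.10]{GL14}).
It is tame, since it is $\Ga$-invariant and $\cA$ is non-trivial, and Proposition \ref{prop:cover} applies.

Suppose $h$ is not constant. Its differences are $\Ga$-invariant by normality, and so $\phi(g)=h(gv)-h(v)$ defines a height pair $(\Ga,\phi)$. We are in the setting of Section \ref{sec:height} with $k=1$,
and we rescale $h$ as there. Call an edge \emph{steep} if the heights of its endpoints differ by $1$. From every vertex there is a ray of steep edges going upwards, and one going downwards.
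A \emph{crossing} is a doubly infinite SAW that descends along steep edges except for finitely many steps.

\begin{lemma}\label{lem:crossing}
Some crossing visits an orbit twice.
\end{lemma}

\begin{proof}
Let $\langle w,v\rangle$ be steep with $h(w)>h(v)$. Then $|\cA_wv|>|\cA_vw|$, and so there exists $a\in\cA_w$ with $av\ne v$. Note that an element of $\cA$ which fixes a vertex preserves $h$.

If $|\cA_vw|\ge2$, choose $w'\in\cA_vw\setminus\{w\}$ and then $v'\in\cA_{w'}v\setminus\{v\}$. The SAW $w,v,w',v'$ extends to a crossing by means of steep rays, upwards from $w$ and downwards from $v'$.

Suppose instead that $\cA_v\subseteq\cA_w$. Let $\rho$ be a downward ray from $v$ whose directed edges are $\Ga$-images of $(w,v)$. By normality, $\cA_{\rho_{i+1}}\subseteq\cA_{\rho_i}$.
Thus $a$ fixes no vertex of $\rho$, and the rays $\rho$ and $a\rho$ are disjoint. Let $K$ be the component of $G-w$ containing $\rho$.

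If $K$ has a vertex higher than $w$, follow a SAW in $K$ from $v$ until it first rises above $w$, and continue upwards along a steep ray. Let $y$ be the last vertex of this infinite SAW in $\rho\cup a\rho$.
Now descend along this SAW to $y$, climb the ray $\rho$ or $a\rho$ containing $y$, pass through $w$, and descend the other ray. This crossing visits both $v$ and $av$.

Otherwise $h\le h(w)$ on $K$. Since $w$ has a higher neighbour, $(w,K)$ is a branch. Let $\pi$ be a SAW in this branch as in \eqref{eq:nobranch}, ending at $y$, and precede it by a steep ray descending to $w$.
Choose $g\in\Ga$ with $gw=y$. With $y$ removed, our walk is connected and has unbounded height, so it avoids the component $gK$ of $G-y$. We complete the crossing by continuing along $g\rho$.
\end{proof}

A sufficiently long finite part of this crossing is a downward bridge that visits an orbit twice. Its reversal $\beta^*$ is an upward bridge with the same property.

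Let $z=1/\mu$, and let $\cB$ be a finite set of upward cores in $\cW$ from a vertex $o$, with weight $b$. Since $k=1$, each is prolonged to a bridge by one step at each end.
Given $\beta_1,\dots,\beta_j\in\cB$, build a SAW from $o$ in $j$ stages. Stage $i$ comprises a $\Ga$-image of the prolonged $\beta_i$, followed by a $\Ga$-image of $\beta^*$. The images are chosen by a fixed rule from the current vertex and the start of the bridge.

Read the resulting SAW from the first vertex of the core of some stage. The first repetition of an orbit occurs after the end of that core, and no later than the end of the stage.
This leaves at most $|\beta^*|+1$ possibilities for the length of the core, and at most $A:=\De(|\beta^*|+1)$ for the member of $\cB$, where $\De$ is the degree of $G$.
By \eqref{eq:subexp}, $(z^{2+|\beta^*|}b/A)^j\le e^{o(j)}$, whence $b\le A\mu^{2+|\beta^*|}$. The same bound holds for downward cores.

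The cores in $\cW$ from $o$ therefore have finite total weight. By $\Ga$-invariance, and since each core has at most two classes, $\sum_wb_w(\cW)<\infty$.
Lemma \ref{lem:decomp} with $\theta=1$ shows that $\sup_v\sum_n\si_n(v;\cW)z^n<\infty$, and $\mu(\cW)<\mu$ by Lemma \ref{lem:root}(b). \qed

\begin{thebibliography}{99}

\bibitem{Ben} I. Benjamini, \emph{Coarse Geometry and Randomness}, Lecture Notes in Math., vol.\ 2100, Springer, 2013.

\bibitem{BGT} E. Breuillard, B. Green, and T. Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 115--221.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana \textbf{9} (1993), 293--314.

\bibitem{EH} P. Easo and T. Hutchcroft, \emph{The critical percolation probability is local}, arXiv:2310.10983.

\bibitem{GM} L. A. Gilch and S. M\"uller, \emph{Counting self-avoiding walks on free products of graphs}, Discrete Math. \textbf{340} (2017), 325--332.

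\bibitem{G26} G. R. Grimmett, \emph{SAWs, trails, kites, patterns}, arXiv:2611.00816.

\bibitem{GHP} G. R. Grimmett, A. E. Holroyd, and Y. Peres, \emph{Extendable self-avoiding walks}, Ann. Inst. Henri Poincar\'e D \textbf{1} (2014), 61--75.

\bibitem{GL14} G. R. Grimmett and Z. Li, \emph{Strict inequalities for connective constants of transitive graphs}, SIAM J. Discrete Math. \textbf{28} (2014), 1306--1333; arXiv:1301.3091.

\bibitem{GLam} G. R. Grimmett and Z. Li, \emph{Self-avoiding walks and amenability}, Electron. J. Combin. \textbf{24} (2017), paper P4.38.

\bibitem{GLloc} G. R. Grimmett and Z. Li, \emph{Locality of connective constants}, Discrete Math. \textbf{341} (2018), 3483--3497.

\bibitem{GLrev} G. R. Grimmett and Z. Li, \emph{Self-avoiding walks and connective constants}, arXiv:1704.05884.

\bibitem{Ham} J. M. Hammersley, \emph{Percolation processes II. The connective constant}, Proc. Cambridge Philos. Soc. \textbf{53} (1957), 642--645.

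\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, \emph{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. Oxford \textbf{13} (1962), 108--110.

\bibitem{Hut} T. Hutchcroft, \emph{Self-avoiding walk on nonunimodular transitive graphs}, Ann. Probab. \textbf{47} (2019), 2801--2829.

\bibitem{Kes} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{LLP} F. Lehner, C. Lindorfer, and C. Panagiotis, \emph{Self-avoiding walk is ballistic on graphs with more than one end}, arXiv:2403.13121.

\bibitem{Lin} C. Lindorfer, \emph{A general bridge theorem for self-avoiding walks}, Discrete Math. \textbf{343} (2020), 112092.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{MS} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, 1993.

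\bibitem{MaS} S. Martineau and F. Severo, \emph{Strict monotonicity of percolation thresholds under covering maps}, Ann. Probab. \textbf{47} (2019), 4116--4136.

\bibitem{SXZ} H. Song, K.-N. Xiang, and S.-C.-H. Zhu, \emph{Connective constants on Cayley graphs}, arXiv:1410.2591.

\bibitem{TT} R. Tessera and M. C. H. Tointon, \emph{A finitary structure theorem for vertex-transitive graphs of polynomial growth}, Combinatorica \textbf{41} (2021), 263--298; arXiv:1908.06044.

\end{thebibliography}

\end{document}
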